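\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Where the quenched and averaged rate functions agree]{Where the quenched and averaged rate functions of random walks in random environments agree in dimensions two and three}
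\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I_q$ and $I_a$ be the quenched and averaged large deviation rate functions of a nearest-neighbor random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$. For $d=2,3$ we determine the set on which they agree, with no further assumption on the environment. They agree at a nonzero interior point of their domain if and only if that point is dual to an exponential tilt whose one-step normalization is deterministic. A similar criterion holds on the boundary, and for space-time walks in dimensions $1+1$ and $2+1$.

In particular, $I_a<I_q$ on an open set of full measure in the domain unless the environment is deterministic. If the transition probabilities satisfy no nontrivial affine relation, then the two functions agree in their domain only at the origin and where they vanish. This settles, in dimensions two and three, two questions of Yilmaz and Zeitouni.
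\end{abstract}

\maketitle

\section{Introduction}

\subsection{The models}

An \textit{environment} $\omega=(\omega_x)_{x\in\Z^d}$ assigns to each site a probability vector $\omega_x=(\pi(x,x+z))_{z\in\cR}$, where $\cR$ is the set of allowed steps. We always assume that, under the law $\PP$ of the environment,
\begin{equation}\label{iid}
\mbox{the $\omega_x$ are i.i.d., and $\pi(0,z)\geq\kappa$ for all $z\in\cR$ and a constant $\kappa>0$.}
\end{equation}
\textit{Random walk in a random environment} (RWRE) is the Markov chain $(X_n)_{n\geq0}$ with these transition probabilities. Started from $x$, it has the \textit{quenched} law $P_x^\omega$ and the \textit{averaged} law $P_x=\int P_x^\omega\,d\PP$. The expectations under $\PP$, $P_x^\omega$ and $P_x$ are $\EE$, $E_x^\omega$ and $E_x$. We write $(T_y\omega)_x:=\omega_{x+y}$, and $|\cdot|$ is the $\ell_1$ norm.

Our main subject is the \textit{space-only} walk, for which $\cR=\{\pm e_1,\ldots,\pm e_d\}$. We also treat the \textit{space-time} walk, for which $\cR=\{e_d\pm e_i:i<d\}$ and the dimension is written as $(d-1)+1$. The local drift is $v(\omega):=\sum_z\pi(0,z)z$. A walk is \textit{non-nestling} if $\operatorname{ess\,inf}\langle v,\hat u\rangle>0$ for some direction $\hat u$, and \textit{nestling} otherwise. A non-nestling walk has a limiting velocity $\xi_o\neq0$.

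\subsection{Regeneration times}

A regeneration time in direction $\hat u$ is a time at which $\langle X_n,\hat u\rangle$ reaches a new maximum that it never falls below afterwards. For a directionally transient walk, these times cut the path into pieces that are independent under $P_0$ and, apart from the first, identically distributed \cite{SZ}. We assume no transience. However, one case of our proof leads to a walk for which we verify the hypothesis of the following theorem. A sequence is said to \textit{decay rapidly} if it tends to zero faster than every negative power of its index.

\begin{theorem}[Berger, Drewitz and Ram\'irez \cite{BDR}; Sznitman \cite{Sznitman}]\label{ballistic}
Consider a space-only walk satisfying (\ref{iid}) with $d\geq2$, and a Euclidean unit vector $\hat u$. Suppose that the $P_0$-probability of leaving $\{x:\langle x,\hat u\rangle>-R/2,\ |x|\leq R^2\}$ before entering $\{x:\langle x,\hat u\rangle\geq R\}$ decays rapidly in $R$. Then the first regeneration time in direction $\hat u$ has moments of all orders. In particular, $P_0(\langle X_n,\hat u\rangle\leq C\sqrt n)$ decays rapidly for every $C$.
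\end{theorem}

Indeed, the hypothesis implies the polynomial condition $(\mathcal P)_M$ of \cite{BDR} for every $M$. Theorem 1.6 of that paper gives Sznitman's condition (\textbf{T}$'$), under which the moments are finite by \cite{Sznitman}. On the event in the last assertion, one of the first $O(\sqrt n)$ regeneration intervals has length at least of order $\sqrt n$.

\subsection{Previous results on large deviations for RWRE}

For $\theta\in\R^d$, let
$$\psi(\theta,\omega):=\sum_{z\in\cR}\pi(0,z)\e^{\langle\theta,z\rangle}\qquad\mbox{and}\qquad\Psi(\theta):=\operatorname{ess\,sup}\psi(\theta,\cdot).$$

\begin{theorem}[Varadhan \cite{Varadhan}]\label{var}
For a space-only walk satisfying (\ref{iid}), $X_n/n$ obeys a large deviation principle (LDP) under $P_0^\omega$ for $\PP$-a.e.\ $\omega$, and also under $P_0$. The rate functions $I_q\geq I_a$ are deterministic and convex, with domain $\mathcal D:=\{\xi:|\xi|\leq1\}$. They have the same zero set, which is $\{\xi_o\}$ for a non-nestling walk and a (possibly degenerate) line segment through the origin for a nestling one. Moreover,
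\begin{equation}\label{origin}
I_q(0)=I_a(0)=-\log\min_\theta\Psi(\theta).
\end{equation}
\end{theorem}

See also \cite{DRSZ} for (\ref{origin}), and \cite{RSY} for the two LDPs in the space-time case. The convex conjugate of $I_a$ is $\Lambda_a(\theta):=\lim_n\frac1n\log E_0[\e^{\langle\theta,X_n\rangle}]$. For non-nestling space-only walks, $\Lambda_a$ is analytic near $0$ and $I_a$ is analytic near $\xi_o$ \cite{PZ,YilmazA}.

The size of the set $\{I_q=I_a\}$ depends on the dimension. For $d=1$ it was identified by Comets, Gantert and Zeitouni \cite{CGZ}. For $d\geq4$ it has nonempty interior under condition (\textbf{T}) \cite{YilmazE}, and at low disorder \cite{BMRS}.

The work closest to ours is that of Yilmaz and Zeitouni \cite{YZ}. For space-time walks with nondegenerate disorder, they proved that $I_a<I_q$ away from $\xi_o$ when $d=1+1$, and on a punctured neighborhood of $\xi_o$ when $d=2+1$. For space-only walks with $d=2,3$, they found points of strict inequality arbitrarily close to $\xi_o$. This was for small, transversally isotropic perturbations of a biased walk, with deterministic transition probabilities in the directions $\pm e_d$. They asked two questions.
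\begin{itemize}
\item[(Q1)] Does the last conclusion hold for all space-only RWRE with $d=2,3$?
\item[(Q2)] If every coordinate of $v(\omega)$ is random, does $I_q(\xi)=I_a(\xi)$ force $\xi=0$ or $I_a(\xi)=0$?
\end{itemize}
Recently, Ram\'irez, Rolla, Sabot and Weng \cite{RRSW} proved that $I_a<I_q$ on a punctured neighborhood of the origin for $d=2$ and the non-nestling laws that they call non-flat. For a class of flat laws they found a segment of equality by an exponential tilt. They also announce further results near the origin for non-nestling walks with $d=2,3$.

\subsection{Our results}

Define
$$\Theta:=\{\theta\in\R^d:\psi(\theta,\cdot)\mbox{ is $\PP$-a.s.\ constant}\}.$$
This set contains $0$ and depends only on the support of the law of $\omega_0$. For $\theta\in\Theta$, the vectors
$$\pi^\theta(x,x+z):=\pi(x,x+z)\e^{\langle\theta,z\rangle-\Lambda_a(\theta)}$$
form another environment satisfying (\ref{iid}). Its rate functions are
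\begin{equation}\label{tilted}
I_q-\langle\theta,\cdot\rangle+\Lambda_a(\theta)\qquad\mbox{and}\qquad I_a-\langle\theta,\cdot\rangle+\Lambda_a(\theta),
\end{equation}
and the zero set of the second is the subdifferential $\partial\Lambda_a(\theta)$. Hence, by Theorem \ref{var}, $I_q=I_a$ on $\partial\Lambda_a(\theta)$. Our main theorem says that in low dimensions this is the only source of equality at nonzero interior points.

\begin{theorem}\label{main}
Consider a space-only walk satisfying (\ref{iid}) with $d=2$ or $3$.
\begin{itemize}
\item[(a)] If $|\xi|<1$, then $I_q(\xi)=I_a(\xi)$ if and only if $\xi=0$ or $\xi\in\partial\Lambda_a(\theta)$ for some $\theta\in\Theta$.
\item[(b)] If $|\xi|=1$, then $I_q(\xi)=I_a(\xi)$ if and only if
$$\sum_{z\in\cR:\,\langle\xi,z\rangle>0}\langle\xi,z\rangle\,\frac{\pi(0,z)}{\EE[\pi(0,z)]}=1\qquad\PP\mbox{-a.s.}$$
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
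In the setting of Theorem \ref{main}, the following hold.
\begin{itemize}
\item[(a)] If $\omega_0$ is not deterministic, then $I_a<I_q$ on an open set of full Lebesgue measure in $\mathcal D$.
\item[(b)] Suppose that $\sum_zc(z)\pi(0,z)$ is random for every nonconstant $c:\cR\to\R$. Then, for $\xi\in\mathcal D$, $I_q(\xi)=I_a(\xi)$ if and only if $\xi=0$ or $I_a(\xi)=0$.
\item[(c)] If the walk is non-nestling and $\langle v,u\rangle$ is random for every $u\neq0$, then $I_a<I_q$ on a punctured neighborhood of $\xi_o$.
\end{itemize}
\end{corollary}

Part (a) answers (Q1) in the affirmative. Part (b) gives the conclusion of (Q2) under a stronger nondegeneracy assumption. Some strengthening is necessary, as the following example shows.

\begin{remark}
The answer to (Q2) as stated is negative. Take $d=2$, $\pi(0,e_1)=\frac14+\eta$, $\pi(0,e_2)=\frac14-\eta$ and $\pi(0,-e_1)=\pi(0,-e_2)=\frac14$, with $\eta$ uniform on $\{\pm\frac18\}$. Both coordinates of $v=(\eta,-\eta)$ are random. However, $\theta=(s,s)$ lies in $\Theta$ for every $s$. For $s\neq0$, the velocity $\xi$ of the walk in $\pi^\theta$ satisfies $\xi_1+\xi_2=\tanh s\neq0$, and $I_q(\xi)=I_a(\xi)=s\tanh s-\log\cosh s>0$.
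\end{remark}

For space-time walks we remove the restriction to a neighborhood of $\xi_o$.

\begin{theorem}\label{st}
Consider a space-time walk satisfying (\ref{iid}) with $d=1+1$ or $2+1$. For every $\theta\in\R^d$, $I_q=I_a$ at $\nabla\Lambda_a(\theta)$ if and only if $\theta\in\Theta$.
\end{theorem}

As in \cite{YZ}, strict inequality comes from a fractional moment estimate. We use the coarse graining and the idea of a quadratic test statistic from Lacoin's work on directed polymers \cite{Lacoin}. See \cite{CV} for the earlier result in dimension $1+1$, and \cite{Zygouras} for walks in random potentials. Two obstacles restrict the scope of \cite{YZ}.

The first is a correlation condition on the drift along the path, which was verified there by perturbation. We replace the drift by the indicator of a large patch of favorable sites. The path gains exponentially in the diameter of the patch, while all negative contributions are polynomial.

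The second is that the renewal structure of the tilted walk was available only for small tilts of ballistic walks. We construct it for every tilt that we need, starting from the equality $I_q(\xi)=I_a(\xi)$ itself. Bridges and local surgery are classical tools for this purpose, see \cite{Kesten,IV}. The idea behind Lemma \ref{moment}, that growth of a moment of order close to one forces exponential decay, is taken from Junk and Lacoin \cite{JL}.

Section \ref{secfrac} proves the fractional moment estimate for any system of weights with a renewal structure, and deduces Theorem \ref{st}. Section \ref{secso} constructs the renewal structure for space-only walks and proves Theorem \ref{main} and Corollary \ref{cor}. The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on the model, but not on the scale parameters.

\section{Fractional moments and space-time RWRE}\label{secfrac}

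\subsection{Decomposing into bridges}

In this section, $\cR$ is any subset of $\{-1,0,1\}^d$. We fix a linear functional $H$ on $\R^d$, the \textit{height}, that is positive somewhere on $\cR$, and set
$$h_+:=\max_{z\in\cR}|H(z)|,\qquad h_-:=\min\{H(z):z\in\cR,\ H(z)>0\}.$$
Let $w_x=(w_x(z))_{z\in\cR}$ be a bounded nonnegative function of $\omega_x$, the same function for every $x$. A path $\gamma=(\gamma_0,\ldots,\gamma_n)$ with steps in $\cR$ has \textit{length} $n$, \textit{uses} the sites $\gamma_0,\ldots,\gamma_{n-1}$, and has \textit{weight}
$$w(\gamma):=\prod_{i<n}w_{\gamma_i}(\gamma_{i+1}-\gamma_i).$$
For a set $\Gamma$ of paths, let $w(\Gamma):=\sum_{\gamma\in\Gamma}w(\gamma)$ and $\bar w(\Gamma):=\EE[w(\Gamma)]$.

A time $i>0$ is a \textit{record} if $H(\gamma_k)<H(\gamma_i)$ for all $k<i$. A path of length $n\geq1$ is a \textit{bridge} if $H(\gamma_0)\leq H(\gamma_i)<H(\gamma_n)$ for all $i<n$. A \textit{cut} of a bridge is a record $i<n$ such that $H(\gamma_k)\geq H(\gamma_i)$ for all $k\geq i$. A bridge with no cut is \textit{irreducible}, and $\cI$ is the set of irreducible bridges from $0$. The cuts divide a bridge into irreducible \textit{pieces}, each of which gains height at least $h_-$. Consecutive bridges use disjoint sets of sites, so $\bar w$ is multiplicative under concatenation of bridges. Define
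\begin{align*}
W_N&:=w(\mbox{bridges from $0$ with exactly $N$ pieces}),\\
Z(x)&:=w(\mbox{bridges from $0$ to $x$}).
\end{align*}

For the rest of this section, assume that
\begin{equation}\label{renewal}
\bar w\mbox{ is a probability measure on $\cI$ under which the length has finite mean.}
\end{equation}
Define a law $\hat P_x$ on pairs $(\gamma,\omega)$ as follows. The infinite path $\gamma$ starts at $x$ and is a concatenation of i.i.d.\ pieces with law $\bar w$. The $k$th piece ends at time $\tau_k$ at the site $S_k$, with $\tau_0=0$ and $S_0=x$. Given $\gamma$, the $\omega_y$ are independent, and the density of $\omega_y$ with respect to its original law is proportional to $\prod_{i:\gamma_i=y}w_y(\gamma_{i+1}-\gamma_i)$. We write $\hat E_x$ for the expectation and $\mu:=\hat E_0[H(S_1)]$.

Two facts are immediate from the construction. The first is the \textit{renewal property}: given the path up to $\tau_k$ and the environment in $\{H<H(S_k)\}$, the rest of the path and of the environment are distributed as under $\hat P_{S_k}$. The second is that, if $\gamma'$ is a bridge from $0$ to $x$ with $N$ pieces and $\cE$ is determined by the environment in $\{H<H(x)\}$, then
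\begin{equation}\label{bias}
\hat P_0\big((\gamma_i)_{i\leq\tau_N}=\gamma',\ \cE\big)=\EE[w(\gamma')\one_\cE],\qquad\mbox{and hence}\qquad\hat P_0(\cE)\geq\EE[Z(x)\one_\cE].
\end{equation}

Our goal is the estimate
\begin{equation}\label{decay}
\limsup_{N\to\infty}\frac1N\log\EE\big[W_N^{1/2}\big]<0.
\end{equation}

\begin{proposition}\label{frac}
Let $d=2$ or $3$. Assume (\ref{renewal}) and $\hat E_0[\tau_1^2]<\infty$. Suppose that some $p\in[0,\infty)^\cR$ satisfies
\begin{equation}\label{favor}
\sum_zp(z)>1,\qquad\sum_zp(z)H(z)>0,\qquad\PP(w_0(z)\geq p(z)\mbox{ for all }z)>0.
\end{equation}
Then (\ref{decay}) holds.
\end{proposition}

\subsection{Coarse graining}

The next lemma will be applied twice.

\begin{lemma}\label{coarse}
Assume (\ref{renewal}). Suppose that there is a constant $C_0\geq1$ with the following property. For every $\eps>0$, there are an integer $n\geq1$, a map $\chi:\Z^d\to\Z^d$, sets $B_u\subset\Z^d$, and events $A_u$ determined by the environment in $B_u$, such that for all $u,x\in\Z^d$:
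\begin{itemize}
\item[(i)] $\PP(A_u)\leq\eps$;
\item[(ii)] $\hat E_x|\chi(S_n)-\chi(x)|\leq C_0$;
\item[(iii)] with $\hat P_x$-probability at least $1/C_0$, $A_{u'}$ occurs for some $u'$ with $|u'-\chi(x)|\leq C_0$ and $B_{u'}\subset\{H(x)\leq H<H(S_n)\}$.
\end{itemize}
Then (\ref{decay}) holds.
\end{lemma}

\begin{proof}
Let $m:=\lfloor N/n\rfloor$. Call a sequence $y_0=\chi(0),y_1,\ldots,y_m$ in $\Z^d$ admissible if $\prod_{i<m}(1+|y_{i+1}-y_i|)\leq(2+2C_0)^m$. The number of admissible sequences is at most
$$(2+2C_0)^{(d+1)m}\Big(\sum_{y\in\Z^d}(1+|y|)^{-d-1}\Big)^m.$$
Let $A$ be the event that there are an admissible sequence, a set $J$ of at least $m/(2C_0)$ indices $i<m$, and points $(u_i)_{i\in J}$ with $|u_i-y_i|\leq C_0$, such that the $B_{u_i}$ are pairwise disjoint and every $A_{u_i}$ occurs. By independence, $\PP(A)\leq C^m\eps^{m/(2C_0)}$, where $C$ depends only on $C_0$ and $d$. Fix $\eps$ so that this is at most $2^{-m}$.

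Divide the first $mn$ pieces of the path into $m$ blocks of $n$ pieces. Let $G$ be the event that $(\chi(S_{in}))_{i\leq m}$ is admissible and the event in (iii) occurs for at least $m/(2C_0)$ blocks. By the renewal property, (ii) and Markov's inequality, the first requirement fails with probability at most $2^{-m}$. By the renewal property and (iii), the number of successful blocks dominates a binomial variable with parameters $m$ and $1/C_0$. Thus $\hat P_0(G^c)\leq2\e^{-cm}$.

Different blocks occupy disjoint ranges of heights, so $G$ implies $A$. Also, $G$ depends only on the first $N$ pieces and the environment in $\{H<H(S_N)\}$. Therefore (\ref{bias}) gives $\EE[W_N\one_{A^c}]\leq\hat P_0(G^c)$. Since $\EE[W_N]=1$, the Cauchy--Schwarz inequality yields
$$\EE[W_N^{1/2}]\leq\PP(A)^{1/2}+\hat P_0(G^c)^{1/2},$$
which is exponentially small in $N$.
\end{proof}

Fix a linear map $\Pi:\R^d\to\R^{d-1}$ whose kernel is spanned by $\hat E_0[S_1]$. For $L,L'\geq1$, let
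$$\chi_{L,L'}(y):=\big(\lfloor H(y)/L\rfloor,\lfloor\Pi y/L'\rfloor\big)\in\Z^d,$$
with integer parts taken coordinatewise. Since $(H,\Pi)$ is invertible, each level set of $\chi_{L,L'}$ contains at most $CL(L')^{d-1}$ sites.

\subsection{A pattern favored by the path}

We now work under the assumptions of Proposition \ref{frac}. The following lemma takes the place of the correlation condition of \cite{YZ}.

\begin{lemma}\label{pattern}
There are a finite set $F$ with $0\in F\subset\{H\geq0\}$ and an event $\cE$ determined by the environment in $F$ such that
$$\Delta:=\hat P_0(\cE)-(\#F)\,\hat E_0[\tau_1]\,\PP(\cE)>0.$$
\end{lemma}

\begin{proof}
Let $\rho:=\sum_zp(z)>1$. The height of the random walk with step law $p/\rho$ has positive drift. Consider its first $k$ steps. The event that all partial sums of the height increments are nonnegative has probability bounded below uniformly in $k$. So does the event that all partial sums in the reverse order are positive. Both events are increasing in the increments. By Harris' inequality, the $k$ steps form a bridge with probability at least $c$.

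Hence, for some $x$, the bridges of length $k$ from $0$ to $x$ have total $p$-weight at least $c\rho^k(2k+1)^{-d}$. Let $F$ be the set of sites that they use. Then $F\subset\{0\leq H<H(x)\}$ and $\#F\leq(2k+1)^d$. Let $\cE$ be the event that $w_y(z)\geq p(z)$ for all $y\in F$ and $z\in\cR$. It has positive probability, and (\ref{bias}) gives $\hat P_0(\cE)\geq c\rho^k(2k+1)^{-d}\,\PP(\cE)$. It remains to take $k$ large.
\end{proof}

Fix $F$ and $\cE$, and define
$$f_y:=\one_\cE(T_y\omega)-\PP(\cE),\qquad m_y:=\hat E_x[f_y\,|\,\gamma],\qquad\cN:=\{y:\gamma\mbox{ visits }y+F\}.$$
Note that $m_y=0$ for $y\notin\cN$. A \textit{layer} of thickness $L$ is a set $\cL=\{y\in\Z^d:s\leq H(y)<s+L\}$. Call it \textit{good} if
$$\sum_{y\in\cL}m_y\geq\frac{\Delta L}{2\mu}\qquad\mbox{and}\qquad\operatorname{diam}\Pi(\cN\cap\cL)\leq C_1\sqrt L.$$

\begin{lemma}\label{layer}
There are $C_1$ and $L_0$ such that $\hat P_x(\cL\mbox{ is good})\geq0.99$ whenever $L\geq L_0$ and $s>H(x)$.
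\end{lemma}

\begin{proof}
Let $\nu$, $\nu'$ and $\nu''$ be the first indices $i$ for which $H(S_i)$ is at least $s$, $s+L$ and $s+L+\max_FH$, respectively. An interval of length $h_+l$ contains at most $Cl$ of the heights $H(S_i)$. Consequently,
$$\hat P_x(\tau_\nu-\tau_{\nu-1}>l)\leq C\hat E_0[\tau_1\one_{\tau_1>l}],$$
so the length of the $\nu$th piece is tight uniformly in $x$ and $s$. The later pieces are i.i.d. The following statements therefore hold in probability as $L\to\infty$, uniformly in $x$ and $s$.

Both $\nu'-\nu$ and $\nu''-\nu$ equal $(1+o(1))L/\mu$. If $y\in\cN\cap\cL$, then $y+F$ is visited between the times $\tau_{\nu-1}$ and $\tau_{\nu''}$. Hence
$$\#(\cN\cap\cL)\leq(1+o(1))(\#F)\hat E_0[\tau_1]L/\mu.$$
Since $F\subset\{H\geq0\}$, the variable $\hat P_x(T_{S_i}\omega\in\cE\,|\,\gamma)$ is a fixed function of the pieces after $S_i$, with mean $\hat P_0(\cE)$. By the ergodic theorem,
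$$\sum_{y\in\cL}m_y\geq\sum_{\nu\leq i<\nu'}\hat P_x(T_{S_i}\omega\in\cE\,|\,\gamma)-\PP(\cE)\,\#(\cN\cap\cL)\geq(\Delta-o(1))\frac L\mu.$$
Finally, $(\Pi S_i)$ is a centered random walk with finite variance, and the longest of the pieces involved has length $o(\sqrt L)$. Kolmogorov's maximal inequality gives the bound on the diameter when $C_1$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{frac}}

We begin with a variance bound. Let $(g_y)$ be centered variables with $|g_y|\leq2$, such that subfamilies indexed by sets at distance greater than $r:=\operatorname{diam}F$ are independent. For any finitely supported vector $b$ and symmetric matrix $V$,
\begin{equation}\label{variance}
\operatorname{Var}\langle b,g\rangle\leq C\|b\|^2\qquad\mbox{and}\qquad\operatorname{Var}\langle g,Vg\rangle\leq C\|V\|^2,
\end{equation}
where $\|\cdot\|^2$ is the sum of the squared entries. The first bound is clear. For the second, join two of the points $y_1,\ldots,y_4$ if they are within distance $r$. The covariance of $g_{y_1}g_{y_2}$ and $g_{y_3}g_{y_4}$ vanishes if some point is isolated, or if no edge joins the two pairs. In all other cases, $(y_3,y_4)$ is within bounded distance of $(y_1,y_2)$ or $(y_2,y_1)$. Each term of $\langle g,Vg\rangle$ is thus correlated with boundedly many others, and (\ref{variance}) follows.

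\smallskip\noindent\textit{The test.}
We verify the hypotheses of Lemma \ref{coarse}. Let $K$ be a large integer, $L:=4^K$, $n:=\lceil4L/\mu\rceil$ and $\chi:=\chi_{4^K,2^K}$. Call the level sets of $\chi_{4^k,2^k}$ \textit{$k$-boxes}. They form nested partitions of $\Z^d$. Because $d\leq3$, a $k$-box has at most $C16^k$ sites. For $y,y'$ in the $K$-box $\chi^{-1}(u)$, let
$$V_u(y,y'):=\sum_{k=0}^K4^{-k}\one_{\{y\text{ and }y'\text{ lie in the same $k$-box}\}}.$$
This matrix is positive semidefinite. If the smallest box containing $y$ and $y'$ is a $k$-box, then $V_u(y,y')\leq2\cdot4^{-k}$. Hence $\sum_{y'}V_u(y,y')^2\leq CK$, and
\begin{equation}\label{HS}
\|V_u\|^2\leq CKL^2.
\end{equation}
With a constant $c_1>0$ chosen below, set
$$D_u:=\langle f,V_uf\rangle,\qquad A_u:=\{D_u-\EE[D_u]\geq c_1KL\},\qquad B_u:=\chi^{-1}(u)+F.$$
By (\ref{variance}), (\ref{HS}) and Chebyshev's inequality, $\PP(A_u)\leq C/K$. This gives (i). Condition (ii) holds because $\hat E_x[H(S_n-x)]\leq CL$ and $\hat E_x|\Pi(S_n-x)|\leq C\sqrt L$.

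\smallskip\noindent\textit{The contribution of the path.}
For (iii), let $\cL^*$ be the layer on which $\lfloor H/L\rfloor=\lfloor H(x)/L\rfloor+2$. If $C$ and then $K$ are large, the event
\begin{equation}\label{tube}
H(S_n-x)>3L+\max_FH,\qquad\tau_n\leq CL,\qquad\max_{i\leq\tau_n}|\Pi(\gamma_i-x)|\leq C\sqrt L
\end{equation}
has $\hat P_x$-probability at least $0.9$. On this event, $\#(\cN\cap\cL^*)\leq CL$. Moreover, every $K$-box $\chi^{-1}(u)$ that meets $\cN\cap\cL^*$ satisfies $|u-\chi(x)|\leq C$ and $B_u\subset\{H(x)\leq H<H(S_n)\}$.

For each $k$ with $K/2\leq k\leq K$, divide $\cL^*$ into layers of thickness $4^k$. The thicknesses of all these layers add up to at least $KL/2$. By Lemma \ref{layer} and Markov's inequality, the good ones account for at least half of the total with probability at least $0.98$. In a good layer of thickness $4^k$, the vector $m$ is supported on boundedly many $k$-boxes. By the Cauchy--Schwarz inequality,
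$$4^{-k}\sum_{\text{$k$-boxes $Q$ in the layer}}\Big(\sum_{y\in Q}m_y\Big)^2\geq c4^k.$$
Summing over the good layers gives $\sum_u\langle m,V_um\rangle\geq cKL$, where the sum is over the $K$-boxes in $\cL^*$. On the event (\ref{tube}), boundedly many terms are nonzero. So there is a constant $c_1$ such that, with probability at least $0.8$, (\ref{tube}) holds and some $K$-box meeting $\cN\cap\cL^*$ satisfies
$$\Xi:=\langle m,V_um\rangle\geq2c_1KL.$$

\smallskip\noindent\textit{The fluctuations.}
The last event depends only on $\gamma$. Condition on a path for which it holds, fix such a $u$, and write $f=m+g$. Then
$$D_u=\Xi+2\langle V_um,g\rangle+\langle g,V_ug\rangle.$$
The conditional covariance of $f_y$ and $f_{y'}$ equals their covariance under $\PP$ unless $|y-y'|\leq r$ and one of the two sites lies in $\cN$. There are at most $CL$ such pairs in the box, and the entries of $V_u$ are at most $2$. Thus
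$$\hat E_x[D_u\,|\,\gamma]=\EE[D_u]+\Xi+O(L).$$
The conditional law of $\omega$ is a product measure, so (\ref{variance}) applies to $g$. Since $V_u$ is positive semidefinite, $\|V_um\|^2\leq\|V_u\|\,\Xi$. By (\ref{HS}), the conditional variance of $D_u$ is at most
$$C\big(\|V_u\|\,\Xi+\|V_u\|^2\big)\leq C\,\Xi^2/\sqrt K.$$
It follows that $D_u-\EE[D_u]\geq\Xi/2$, and hence that $A_u$ occurs, with conditional probability $1-O(K^{-1/2})$. This proves (iii) with a constant $C_0$ independent of $K$, and Lemma \ref{coarse} completes the proof.\qed

\subsection{Proof of Theorem \ref{st}}

Take $H(x):=\langle x,e_d\rangle$ and $w_x(z):=\pi(x,x+z)\e^{\langle\theta,z\rangle-\Lambda_a(\theta)}$, where now $\Lambda_a(\theta)=\log\EE[\psi(\theta,\cdot)]$. The irreducible bridges are the single steps, (\ref{renewal}) holds, and $W_N=E_0^\omega[\e^{\langle\theta,X_N\rangle-N\Lambda_a(\theta)}]$. Let $\xi:=\nabla\Lambda_a(\theta)$.

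If $\theta\notin\Theta$, then $\sum_zw_0(z)$ is random with mean one, so (\ref{favor}) holds for some $p$. By Proposition \ref{frac} and the Borel--Cantelli lemma, $W_N$ decays exponentially almost surely. The quenched LDP then gives $I_q(\xi)>\langle\theta,\xi\rangle-\Lambda_a(\theta)=I_a(\xi)$. If $\theta\in\Theta$, then the walk in $\pi^\theta$ has limiting velocity $\xi$, so both functions in (\ref{tilted}) vanish at $\xi$.\qed

\section{Inequality of the rate functions for space-only RWRE}\label{secso}

\subsection{Reducing to a killed walk}

Let $\cR=\{\pm e_1,\ldots,\pm e_d\}$. Let $q_x=(q_x(z))_{z\in\cR}$ be a function of $\omega_x$, the same for every $x$, with $\sum_zq_x(z)\leq1$ and $q_x(z)\geq\kappa$ for some (new) $\kappa>0$. Write $\bP_x^\omega$ and $\bP_x$ for the quenched and averaged laws of the walk that jumps according to $q$ and is killed with the remaining probability. Events and expectations involving $X_n$ include survival up to time $n$. Since the environment at a newly visited site is independent of the past,
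\begin{equation}\label{range}
\bP_0(\mbox{the walk jumps from at least $k$ distinct sites})\leq\Big(\EE\sum_zq_0(z)\Big)^k.
\end{equation}
Let $H$ be a linear functional, and use the notation of Section \ref{secfrac} for the weights
$$w_x(z):=q_x(z)\e^{H(z)}.$$

\begin{proposition}\label{core}
Let $d=2$ or $3$. Suppose that
\begin{equation}\label{A1}
\limsup_{n\to\infty}\frac1n\log\bE_0\big[\e^{H(X_n)}\big]\leq0,
\end{equation}
and that there is an $a>0$ such that, for every $a'<a$,
\begin{equation}\label{A2}
\liminf_{n\to\infty}\frac1n\log\bP_0^\omega(H(X_n)\geq a'n)\geq-a\qquad\PP\mbox{-a.s.}
\end{equation}
Then $\sum_zw_0(z)=1$ almost surely.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}(a), given Proposition \ref{core}]
Sufficiency follows from Theorem \ref{var} and (\ref{tilted}). Conversely, suppose that $0<|\xi|<1$ and $I_q(\xi)=I_a(\xi)$. Choose $\theta\in\partial I_a(\xi)$. Then $\xi\in\partial\Lambda_a(\theta)$ and $\lambda:=\Lambda_a(\theta)=\langle\theta,\xi\rangle-I_a(\xi)$. Let $\theta_o$ minimize $\Psi$, and set
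$$q_x(z):=\pi(x,x+z)\e^{\langle\theta_o,z\rangle-\lambda},\qquad H:=\langle\theta-\theta_o,\cdot\rangle,\qquad a:=H(\xi).$$
Since $\lambda\geq-I_a(0)$, (\ref{origin}) gives $\sum_zq_x(z)\leq1$. Condition (\ref{A1}) holds by the definition of $\lambda$. The quenched LDP on small balls around $\xi$ shows that, for every $\eps>0$,
\begin{equation}\label{ball}
\liminf_{n\to\infty}\frac1n\log\bP_0^\omega(|X_n-n\xi|<\eps n)\geq-I_q(\xi)+\langle\theta_o,\xi\rangle-\lambda=-a\qquad\PP\mbox{-a.s.}
\end{equation}
In particular, $a\geq0$. If $a>0$, then (\ref{A2}) holds, and Proposition \ref{core} gives $\theta\in\Theta$. If $a=0$, then (\ref{range}), (\ref{ball}) and $\xi\neq0$ force $\sum_zq_0(z)=1$ almost surely. In that case $\theta_o\in\Theta$ and $\Lambda_a(\theta_o)=\lambda=\langle\theta_o,\xi\rangle-I_a(\xi)$, so $\xi\in\partial\Lambda_a(\theta_o)$.
\end{proof}

We assume the hypotheses of Proposition \ref{core} until the end of Subsection \ref{finish}. Fix a step $z_*$ with $H(z_*)=h_+$. For $t>0$, let $\sigma_t$ and $\sigma_{-t}$ be the first times at which $H(X_i-X_0)\geq t$ and $H(X_i-X_0)\leq-t$, respectively. Let $\beta$ be the first time at which $H(X_i-X_0)<0$.

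\begin{lemma}\label{basic}
We have $\bar w(\cI)\leq1$ and $\EE[Z(x)]\leq1$ for all $x$. For all $t,r>0$,
\begin{equation}\label{climb}
\bP_0(\sigma_t<\beta)\leq\e^{-t},\qquad\bP_0\Big(\sigma_t<\infty,\ \max_{i\leq\sigma_t}|X_i|\leq r\Big)\leq(2r+1)^d\e^{-t}.
\end{equation}
Moreover, there are numbers $t_n=an+o(n)$ and $\delta_n=o(n)$ such that
\begin{equation}\label{lower}
\lim_{n\to\infty}\PP\Big(\max_{|y|\leq n}\bP_y^\omega(\sigma_{t_n}\leq n,\ \sigma_{t_n}<\beta)\geq\e^{-t_n-\delta_n}\Big)=1.
\end{equation}
\end{lemma}

\begin{proof}
Multiply the weight of each step by $\e^{-s}$, where $s>0$. By (\ref{A1}), the mean weight of all bridges from $0$ becomes finite. It is a geometric series whose ratio is the mean weight of $\cI$. Letting $s\downarrow0$ gives $\bar w(\cI)\leq1$.

Thus $\bar w$ defines a possibly terminating sequence of i.i.d.\ pieces, and $\bar w(\gamma)$ is the probability that this sequence begins with the pieces of $\gamma$. Hence $\bar w(\Gamma)\leq1$ for any set $\Gamma$ of bridges from $0$ none of which is an initial segment of another. This gives $\EE[Z(x)]\leq1$ and the first bound in (\ref{climb}).

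If $\sigma_t<\infty$, let $y$ be the first site of minimal height visited before $\sigma_t$. After its first visit to $y$, the walk rises by $t$ without going below $H(y)$. The strong Markov property and a union bound over $y$ give the second bound in (\ref{climb}). They also give
$$\bP_0^\omega(H(X_n)\geq t)\leq\sum_{|y|\leq n}\bP_y^\omega(\sigma_t\leq n,\ \sigma_t<\beta).$$
Now (\ref{lower}) follows from (\ref{A2}) by letting $a'$ increase to $a$ sufficiently slowly with $n$.
\end{proof}

\subsection{Creating cuts}

Let $\ell\geq1$ be an integer. An \textit{$\ell$-cut} of a bridge $\gamma$ of length $n$ is a record $i<n$ such that $H(\gamma_k)\geq H(\gamma_i)$ for $i+\ell\leq k\leq n$. The next lemma says that bridges with many $\ell$-cuts and few cuts have small weight.

\begin{lemma}\label{surgery}
Let $j$ be an integer with $1\leq j\leq m/\ell$. The set $\Gamma$ of bridges from $0$ that have at least $m$ $\ell$-cuts and at most $j$ cuts satisfies
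$$\bar w(\Gamma)\leq\big(C\ell^{d+4}j/m\big)^j.$$
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$, there are at least $(m/(\ell j))^j$ ways to choose $\ell$-cuts $i_1<\cdots<i_j$ that are at least $\ell$ apart. Given such a choice, let $i_0:=0$ and let $i_{j+1}$ be the length of $\gamma$. Put $H_r:=H(\gamma_{i_r})$. For $0\leq r\leq j$, let $i_r'$ be the first time from which on the path stays in $\{H\geq H_r\}$. Then $i'_0=0$ and $i_r\leq i'_r\leq\min(i_r+\ell,i_{r+1})$. We split $\gamma$ into the \textit{links} $\gamma[i_r,i'_r]$, $1\leq r\leq j$, and the \textit{main parts} $\gamma[i'_r,i_{r+1}]$, $0\leq r\leq j$. Some of these may have length zero. Together they determine $\gamma$ and the choice.

A link has length at most $\ell$ and gains height at most $h_+$. In every environment, the total weight of such paths with given endpoints is therefore at most $(\ell+1)\e^{h_+}$. There are at most $(2\ell+1)^d$ possible displacements for each link. Once these displacements and the shapes of the main parts are fixed, the weights of the main parts are independent, because the $r$th one uses only sites in $\{H_r\leq H<H_{r+1}\}$.

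Insert the step $z_*$ in front of each main part. This turns it into a bridge, and multiplies its weight by at least $\kappa$. We have $H\leq H_r+\ell h_+$ on $\gamma$ up to time $i'_r$, and $H\geq H_{r+1}-\ell h_+$ from time $i_{r+1}$ on. So a cut of the new bridge at a height strictly between these two values is also a cut of $\gamma$. The heights of distinct cuts differ by at least $h_-$. Hence the $j+1$ new bridges have at most $C_2\ell(j+1)$ pieces in total, for an integer constant $C_2$. Since $\bar w(\cI)\leq1$, the sum of the products of the mean weights over all such $(j+1)$-tuples of bridges from $0$ is at most
$$\binom{C_2\ell(j+1)}{j+1}\leq(C\ell)^{j+1}.$$
Altogether, $(m/(\ell j))^j\,\bar w(\Gamma)\leq(C\ell^{d+1})^j(C\ell/\kappa)^{j+1}$, which implies the claim.
\end{proof}

\subsection{The renewal structure}

Let $\cB_n$ be the set of bridges from $0$ that have length at most $n$ and end on first reaching $\{H\geq t_n\}$. By (\ref{lower}) and translation invariance,
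\begin{equation}\label{Bn}
\bar w(\cB_n)^{1/2}\geq\EE\big[w(\cB_n)^{1/2}\big]\geq\e^{-o(n)}.
\end{equation}

\begin{lemma}\label{structure}
Condition (\ref{renewal}) holds, and (\ref{decay}) fails.
\end{lemma}

\begin{proof}
Fix a large $K>h_+$ and let $m:=\lfloor t_n/K\rfloor-1$. For $1\leq u\leq m$, \textit{slab} $u$ is the set $\{uK\leq H<(u+1)K\}$. A \textit{crossing} of a slab is a sojourn in it that is entered from below and left through the top. Every path in $\cB_n$ crosses every slab. Let $\cB'_n$ consist of those that cross at least $m/2$ slabs more than once. We first show that $\cB_n'$ is negligible.

For $uK\leq H(x)<uK+h_+$, let $\rho_u(x)$ be the $\bP_x^\omega$-probability of leaving slab $u$ through the top. It depends only on the environment in that slab. Since $\kappa\rho_u(x)\leq\bP^\omega_{x-z_*}(\sigma_K<\beta)$, (\ref{climb}) gives
$$\EE[\rho_u(x)]\leq\zeta:=\kappa^{-1}\e^{-K}<1.$$

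For a path in $\cB_n'$, note the starting time and site of the first crossing and of the last crossing of each slab. The first crossings occur in the order of the slabs, and so do the last ones. We thus obtain two sequences of $m$ points in $\Z^{d+1}$, each with total variation at most $2n$ when started from the origin. The number of such pairs of sequences is at most
\begin{equation}\label{count}
\Big(\e^{2n/K}\Big(\sum_{y\in\Z^{d+1}}\e^{-|y|/K}\Big)^m\Big)^2\leq\e^{Cn(\log K)/K}.
\end{equation}
Fix these data. Let $x_u$ and $x'_u$ be the two sites in slab $u$, and let $J$ be the set of slabs for which the two times differ. Distinct crossings do not overlap in time. By the Markov property at the prescribed times, the quenched probability that the walk begins with a path of $\cB_n'$ having these data is at most
$$\prod_{u=1}^m\rho_u(x_u)\prod_{u\in J}\rho_u(x'_u).$$
By the independence of the slabs and the Cauchy--Schwarz inequality, the square root of this product has mean at most $\zeta^{(m+\#J)/2}\leq\zeta^{3m/4}$. The weight of a path in $\cB_n$ is at most $\e^{t_n+h_+}$ times its probability. Since $mK\geq t_n-2K$, we conclude that
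$$\EE\big[w(\cB'_n)^{1/2}\big]\leq\exp\big\{-t_n/4+Cn(\log K)/K+CK\big\}.$$
Fix $K$ so that this is exponentially small in $n$.

Now take a path in $\cB_n\setminus\cB_n'$. If it crosses slab $u\geq2$ only once, then it stays in $\{H\geq uK\}$ after $\sigma_{(u+1)K}$. The record $\sigma_{(u-1)K}$ is then an $\ell$-cut provided that $\sigma_{(u+1)K}-\sigma_{(u-1)K}\leq\ell$. These differences add up to at most $2n$, so at most $2n/\ell$ of them exceed $\ell$. For a sufficiently large fixed $\ell$ and all large $n$, the path therefore has at least $m/4$ $\ell$-cuts.

Let $j:=\lfloor\eta n\rfloor$. If $\eta>0$ is small, Lemma \ref{surgery} shows that the paths in $\cB_n\setminus\cB_n'$ with at most $j$ cuts have mean weight at most $2^{-j}$. In view of (\ref{Bn}), the set $\cB''_n$ of bridges from $0$ with length at most $n$ and more than $j$ cuts satisfies
\begin{equation}\label{manycuts}
\bar w(\cB''_n)^{1/2}\geq\EE\big[w(\cB''_n)^{1/2}\big]\geq\e^{-o(n)}.
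\end{equation}
Since $\bar w(\cB_n'')\leq n\,\bar w(\cI)^j$, we must have $\bar w(\cI)=1$. Next, $\bar w(\cB_n'')\leq n\hat P_0(\tau_j\leq n)$, which would be exponentially small if $\tau_1$ had infinite mean. This proves (\ref{renewal}). Finally, $w(\cB_n'')^{1/2}\leq\sum_{j<N\leq n}W_N^{1/2}$, so (\ref{manycuts}) rules out (\ref{decay}).
\end{proof}

In order to apply Proposition \ref{frac}, we need a second moment for $\tau_1$. The next two subsections provide the ingredients.

\subsection{A moment of order greater than one}

\begin{lemma}\label{moment}
Let $s:=1+1/(4d)$. Then $\EE[Z(x)^s]\leq1$ for every $x$.
\end{lemma}

\begin{proof}
Otherwise, there is a finite set of bridges from $0$ to some $x_*$ whose weight $Y$ satisfies $\rho:=\EE[Y^s]>1$. The product $Y_k:=\prod_{i<k}Y\circ T_{ix_*}$ has independent factors, and
$$Y_k\leq Z(kx_*),\qquad Y_k\leq C^k,\qquad\EE[Y_k]\leq1,\qquad\EE[Y_k^s]=\rho^k.$$
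For each large $k$, there is an $M\geq\rho^{k/(2s)}$ with $\PP(Y_k\geq M)\geq M^{-s}$. If there were none, integrating the tail would give $\rho^k\leq\rho^{k/2}+sk\log C$. Let $\cE':=\{Y_k\geq M\}$ and $L:=M^{1/(2d)}$. Then $k=O(\log L)$. By Markov's inequality and (\ref{bias}),
$$\PP(\cE')\leq L^{-2d}\qquad\mbox{and}\qquad\hat P_0(\cE')\geq M^{1-s}=L^{-1/2}.$$
The event $\cE'$ is determined by the environment in a set $F'\subset\{0\leq H<kH(x_*)\}$ that lies within distance $Ck$ of the origin.

We apply Lemma \ref{coarse} with $n:=\lceil6L/\mu\rceil$, $\chi:=\chi_{L,L}$, $B_u:=\chi^{-1}(u)+F'$ and
$$A_u:=\{T_y\omega\in\cE'\mbox{ for some }y\in\chi^{-1}(u)\}.$$
We have $\PP(A_u)\leq CL^{-d}$, which gives (i). Condition (ii) follows from $\hat E_0[\tau_1]<\infty$.

For (iii), let $i$ run over the multiples of $\lceil kH(x_*)/h_-\rceil$ in $[n/3,2n/3]$. There are at least $cL/\log L$ of them. By the renewal property, the events $\{T_{S_i}\omega\in\cE'\}$ are independent under $\hat P_x$, and each has probability at least $L^{-1/2}$. So one of them occurs with probability tending to one as $k\to\infty$. By the law of large numbers, with probability tending to one, $\tau_n\leq CL$, $H(S_n-x)>5.9L$, and $1.9L<H(S_i-x)<4.1L$ for all these $i$. In that case $u:=\chi(S_i)$ satisfies $|u-\chi(x)|\leq C$ and $B_u\subset\{H(x)\leq H<H(S_n)\}$. Thus (iii) holds, and (\ref{decay}) follows. This contradicts Lemma \ref{structure}.
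\end{proof}

\subsection{The untilted walk dies or descends}

\begin{lemma}\label{descend}
The sequence $\bP_0(H(X_n)\geq-\sqrt n)$ decays rapidly.
\end{lemma}

\begin{proof}
Suppose first that killing occurs, that is, $\PP(\sum_zq_0(z)\leq1-\delta)\geq\delta$ for some $\delta>0$. Let $r:=\lfloor c\log n\rfloor$, with $c$ so small that $\kappa^r\geq n^{-1/2}$. Outside an event of $\PP$-probability at most $(2n+1)^d\e^{-c'r^d}$, every $x$ with $|x|\leq n$ is within distance $r$ of a site with killing probability at least $\delta$. In such an environment, the walk survives $n$ steps with probability at most $(1-\delta n^{-1/2})^{\lfloor n/(r+1)\rfloor}$. Both bounds decay rapidly, the first because $d\geq2$.

From now on $\sum_zq_0(z)=1$. The walk is then an ordinary RWRE, and by ellipticity it leaves every slab. We verify the hypothesis of Theorem \ref{ballistic} in the direction in which $H$ decreases.

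\smallskip\noindent\textit{Step 1: descending has no exponential cost.}
We claim that, for every $\eps>0$ and all large $n$,
\begin{equation}\label{down}
\bP_0(\sigma_{-t_n}<\sigma_{\eps n})\geq n^{-d-1}.
\end{equation}
Suppose that this fails along a subsequence. Along it, by Markov's inequality, with $\PP$-probability tending to one we have $\bP_x^\omega(\sigma_{\eps n}<\sigma_{-t_n})\geq1/2$ for all $|x|\leq2n$. The bridges in (\ref{lower}) can then be prolonged, and so
$$\max_{|y|\leq n}\bP_y^\omega(\sigma_{t_n+\eps n}<\beta)\geq\tfrac12\e^{-t_n-\delta_n}$$
with probability tending to one. But by (\ref{climb}), the mean of the left side is at most $(2n+1)^d\e^{-t_n-\eps n}$. This contradiction proves (\ref{down}).

Precede the event in (\ref{down}) by $\lceil\eps n/h_+\rceil$ steps equal to $-z_*$. This shows that the walk descends by $t_n$ without rising above its initial height with probability at least $\e^{-C\eps n}$. As $\eps$ is arbitrary and $t_n/n\to a>0$, for every $\eps>0$ there are finite $t,r>0$ such that
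$$\bP_0\big(\sigma_{-t}\leq r,\ H(X_i)\leq0\mbox{ for all }i\leq\sigma_{-t}\big)\geq\e^{-\eps t}.$$
Successive descents of this kind use disjoint sets of sites. Concatenating $\lceil2L/t\rceil$ of them, we obtain, for all large $L$,
\begin{equation}\label{descent}
\bP_0\big(\sigma_{-2L}\leq L^2,\ H(X_i)\leq0\mbox{ for all }i\leq\sigma_{-2L}\big)\geq\e^{-3\eps L}.
\end{equation}

\smallskip\noindent\textit{Step 2: lateral confinement.}
Fix $0<\eps<1/(8d)$ and let $\sigma:=\min(\sigma_L,\sigma_{-L})$. Call a time $i$ \textit{exposed} if the set
$$\{y:|y-X_i|\leq L^2+1,\ H(y)\leq H(X_i)-h_+\}$$
has not been visited by time $i$. At an exposed time $i<\sigma$, the walk may take the step $-z_*$ and then perform the descent (\ref{descent}) using only unvisited sites. Given the past, it thus has probability at least $\kappa\e^{-3\eps L}$ of achieving $\sigma\leq i+L^2+1$.

If $i<\sigma$ is not exposed, then some earlier position is within distance $L^2+1$ of $X_i$ and lower by at least $h_+$. This can be repeated at most $2L/h_+$ times. So every position before $\sigma$ is within distance $CL^3$ of the position at an exposed time before $\sigma$. If the walk reaches distance $\e^{4\eps L}$ by time $\sigma$, there are therefore at least $cL^{-3}\e^{4\eps L}$ exposed times before $\sigma$. Choosing them greedily to be more than $L^2+1$ apart, we obtain at least $cL^{-5}\e^{4\eps L}$ successive stopping times at which the above attempt fails. Hence, for large $L$,
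$$\bP_0\Big(\max_{i\leq\sigma}|X_i|>\e^{4\eps L}\Big)\leq\exp\{-c\kappa L^{-5}\e^{\eps L}\}\leq\e^{-L}.$$
Let $G$ be the event that $\sigma=\sigma_{-L}$ and $|X_i-X_0|\leq\e^{4\eps L}$ for all $i\leq\sigma$. The last display and the second bound in (\ref{climb}) give $\bP_0(G^c)\leq\e^{-L/2}$ for large $L$.

\smallskip\noindent\textit{Step 3: iteration.}
Let $R$ be a large integer and $L:=(\log R)/(4\eps)$. Ask for $G$ to occur $R$ times in succession, restarting at $\sigma$ each time. The first failure, if there is one, starts within distance $R^2$ of the origin. By the quenched Markov property and a union bound over its index and starting site, a failure has probability at most $R(2R^2+1)^dR^{-1/(8\eps)}$. If there is no failure, then the walk reaches $\{H\leq-RL\}$ without leaving $\{H<L\}\cap\{|x|\leq R^2\}$. Since $\eps$ can be arbitrarily small, Theorem \ref{ballistic} applies, and the lemma follows.
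\end{proof}

\subsection{Finishing the proof of Proposition \ref{core}}\label{finish}

\begin{lemma}\label{allmoments}
The sequence $\hat P_0(\tau_1=n)$ decays rapidly.
\end{lemma}

\begin{proof}
Let $\ell:=\lceil n^{1/(2d+10)}\rceil$. Call a bridge of length $n$ \textit{slow} if $H(\gamma_k)\leq H(\gamma_i)$ for some $i$ and $k\geq i+\ell$. Let $Y$ be the weight of the slow bridges of length $n$ from $0$. We first show that $\EE[Y]$ decays rapidly.

Let $U_m(x)$ be the weight of all paths of length $m$ from $x$, and let $U'_m(x)$ be the weight of those that end in $\{H\leq H(x)\}$. Integrating the second bound in (\ref{climb}) gives
$$\EE[U_m(x)]=\bE_0[\e^{H(X_m)}]\leq1+h_+m(2m+1)^d.$$
Also, $\EE[U_m'(x)]\leq\e^{-\sqrt m}+\bP_0(H(X_m)\geq-\sqrt m)$, which decays rapidly by Lemma \ref{descend}. Splitting a slow bridge at the times $i$ and $k$, we get
$$Y\leq\sum_{0\leq i,\ i+\ell\leq k\leq n}\ \sum_{|x|,|y|\leq n}U_i(0)\,U'_{k-i}(x)\,U_{n-k}(y).$$
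Subadditivity of the cube root and H\"older's inequality show that $\EE[Y^{1/3}]$ decays rapidly in $n$. On the other hand, $Y\leq\sum_{|x|\leq n}Z(x)$, so $\EE[Y^s]\leq(2n+1)^{ds}$ by Lemma \ref{moment}. Since $1/3<1<s$, another application of H\"older's inequality shows that $\EE[Y]$ decays rapidly.

In a bridge that is not slow, every record before time $n$ is an $\ell$-cut, and every time interval $(i,i+\ell]$ contains a record. For large $n$, such a bridge has at least $n/(2\ell)$ $\ell$-cuts. By Lemma \ref{surgery}, for each fixed $j$, the irreducible ones have mean weight at most $(C\ell^{d+5}j/n)^j=O(n^{-j/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Suppose that $\sum_zw_0(z)>1$ with positive probability. Choose $p$ satisfying the first and third conditions in (\ref{favor}). Since $\sum_zq_0(z)\leq1$, we have
$$\sum_zp(z)H(z)\geq\sum_zp(z)\big(1-\e^{-H(z)}\big)\geq\sum_zp(z)-1>0.$$
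By Lemmas \ref{structure} and \ref{allmoments}, all the hypotheses of Proposition \ref{frac} are satisfied. Hence (\ref{decay}) holds, contrary to Lemma \ref{structure}.

Therefore $\sum_zw_0(z)\leq1$ almost surely, and $w$ is itself the kernel of a killed walk. Each path in $\cB_n$ uses at least $t_n/h_+$ distinct sites, and none is an initial segment of another. So (\ref{range}), applied to $w$, gives $\bar w(\cB_n)\leq(\EE\sum_zw_0(z))^{t_n/h_+}$. By (\ref{Bn}), $\EE\sum_zw_0(z)=1$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}

Let $|\xi|=1$. We apply Section \ref{secfrac} with the step set $\cR_\xi:=\{z\in\cR:\langle\xi,z\rangle>0\}$ and
$$H(x):=\sum_{z\in\cR_\xi}\langle x,z\rangle,\qquad w_x(z):=\langle\xi,z\rangle\frac{\pi(x,x+z)}{\EE[\pi(0,z)]}.$$
The irreducible bridges are the single steps, and $\bar w$ is a step law with mean $\xi$. Put
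$$J:=\sum_{z\in\cR_\xi}\langle\xi,z\rangle\log\frac{\langle\xi,z\rangle}{\EE[\pi(0,z)]},\qquad Y_n:=P_0^\omega(|X_n-n\xi|\leq\eps n).$$
Keeping only the paths with steps in $\cR_\xi$ and using the law of large numbers, we see that $\EE[Y_n]\geq\e^{-nJ-C\eps n}$ for large $n$. Hence $I_a(\xi)\leq J$. If $\sum_zw_0(z)=1$ almost surely, then $w$ is a Markov kernel, and the same argument bounds $Y_n$ from below with probability tending to one. In that case $I_q(\xi)\leq J$.

For the opposite bounds, consider any nearest-neighbor path that contributes to $Y_n$. Call a step \textit{fresh} if it ends at a record of $H$. There are at least $(1-\eps)n$ fresh steps, all in $\cR_\xi$, and $z\in\cR_\xi$ occurs $n\langle\xi,z\rangle+O(\eps n)$ times among them. They form at most $\eps n+1$ runs, which use disjoint ranges of heights. The quenched probability of the path is at most $\e^{-nJ+C\eps n}$ times the product of the weights of its runs.

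Fix the times and directions of the other steps, and the starting sites $x_i$ of the runs. Counting as in (\ref{count}), there are at most $\e^{Cn\eps\log(1/\eps)}$ choices when $\eps$ is small and $n$ is large. For each choice, the sum over the runs is at most $\prod_iW_{N_i}\circ T_{x_i}$, where $N_i$ is the length of the $i$th run. These factors are independent. Thus, for $\alpha\in\{1/2,1\}$,
$$\EE[Y_n^\alpha]\leq\e^{-\alpha nJ+Cn\eps\log(1/\eps)}\max_{(N_i)}\prod_i\EE[W_{N_i}^\alpha],$$
where the maximum is over at most $\eps n+1$ lengths with sum at least $(1-\eps)n$.

Taking $\alpha=1$ and letting $\eps\downarrow0$ gives $I_a(\xi)=J$. Hence $I_q(\xi)=I_a(\xi)$ if $\sum_zw_0(z)=1$ almost surely. Otherwise this sum is random with mean one, so Proposition \ref{frac} gives $\EE[W_N^{1/2}]\leq C\e^{-cN}$. Taking $\alpha=1/2$ and using the Borel--Cantelli lemma, we obtain $I_q(\xi)\geq J+2c$.\qed

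\subsection{Proof of Corollary \ref{cor}}

(a) Let $p\neq p'$ be in the support of the law of $\omega_0$. The nonzero analytic function $\theta\mapsto\sum_z(p(z)-p'(z))\e^{\langle\theta,z\rangle}$ vanishes on $\Theta$, so $\Theta$ is a null set.

Suppose that $\theta\in\Theta$ and that $\pi^\theta$ is nestling. For each $u\neq0$, some vector in the support of $\pi^\theta(0,\cdot)$ has nonnegative drift in direction $u$. Strict convexity of the exponential then gives $\Psi(\theta+u)>\Psi(\theta)$. So there is at most one such $\theta$, and for it $\partial\Lambda_a(\theta)$ is contained in a line by Theorem \ref{var}. For every other $\theta\in\Theta$, the environment $\pi^\theta$ is non-nestling, so $\Lambda_a$ is analytic near $\theta$. Smooth maps of $\R^d$ preserve null sets, and hence $\bigcup_{\theta\in\Theta}\partial\Lambda_a(\theta)$ is null. The claim follows from Theorem \ref{main}(a) and the continuity of both rate functions in the interior of $\mathcal D$.

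(b) The hypothesis implies that $\Theta=\{0\}$ and that the condition in Theorem \ref{main}(b) never holds. The set $\partial\Lambda_a(0)$ is the zero set of $I_a$.

(c) If $\theta_k\in\Theta\setminus\{0\}$, $\theta_k\to0$ and $\theta_k/|\theta_k|\to u$, then $\langle v,u\rangle=\lim_k(\psi(\theta_k,\cdot)-1)/|\theta_k|$ is deterministic. Therefore $0$ is isolated in $\Theta$. For $\xi$ near $\xi_o$, the only $\theta$ with $\xi\in\partial\Lambda_a(\theta)$ is $\nabla I_a(\xi)$. This vector is close to $0$, and it vanishes only if $\xi=\xi_o$. Now apply Theorem \ref{main}(a).\qed

\section{Open problems}

\begin{enumerate}
\item The proof of Theorem \ref{main} is by contradiction and gives no useful bound on $I_q-I_a$. How fast does this difference vanish near $\xi_o$ in the setting of Corollary \ref{cor}(c)?
\item Does Theorem \ref{main} hold without uniform ellipticity, for instance in Dirichlet environments?
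\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BMRS} R. Bazaes, C. Mukherjee, A. F. Ram\'irez and S. Saglietti. Quenched and averaged large deviations for random walks in random environments: the impact of disorder. \textit{Ann. Appl. Probab.} 33 (2023).

\bibitem{BDR} N. Berger, A. Drewitz and A. F. Ram\'irez. Effective polynomial ballisticity conditions for random walk in random environment. \textit{Comm. Pure Appl. Math.} 67 (2014).

\bibitem{CGZ} F. Comets, N. Gantert and O. Zeitouni. Quenched, annealed and functional large deviations for one-dimensional random walk in random environment. \textit{Probab. Theory Related Fields} 118 (2000).

\bibitem{CV} F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. \textit{ALEA} 2 (2006).

\bibitem{DRSZ} A. Drewitz, A. F. Ram\'irez, S. Saglietti and Z. Zheng. Large deviations at the origin of random walk in random environment. arXiv:2411.13875.

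\bibitem{IV} D. Ioffe and Y. Velenik. Stretched polymers in random environment. arXiv:1011.0266.

\bibitem{JL} S. Junk and H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

\bibitem{Kesten} H. Kesten. On the number of self-avoiding walks. \textit{J. Math. Phys.} 4 (1963).

\bibitem{Lacoin} H. Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \textit{Comm. Math. Phys.} 294 (2010).

\bibitem{PZ} J. Peterson and O. Zeitouni. On the annealed large deviation rate function for a multi-dimensional random walk in random environment. \textit{ALEA} 6 (2009).

\bibitem{RRSW} A. F. Ram\'irez, L. Rolla, C. Sabot and W. Weng. Local geometry of large deviations near the origin of random walks in random environment. arXiv:2612.31284.

\bibitem{RSY} F. Rassoul-Agha, T. Sepp\"al\"ainen and A. Yilmaz. Averaged vs.\ quenched large deviations and entropy for random walk in a dynamic random environment. arXiv:1607.07000.

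\bibitem{Sznitman} A.-S. Sznitman. An effective criterion for ballistic behavior of random walks in random environment. \textit{Probab. Theory Related Fields} 122 (2002).

\bibitem{SZ} A.-S. Sznitman and M. Zerner. A law of large numbers for random walks in random environment. \textit{Ann. Probab.} 27 (1999).

\bibitem{Varadhan} S. R. S. Varadhan. Large deviations for random walks in a random environment. \textit{Comm. Pure Appl. Math.} 56 (2003).

\bibitem{YilmazA} A. Yilmaz. Averaged large deviations for random walk in a random environment. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} 46 (2010).

\bibitem{YilmazE} A. Yilmaz. Equality of averaged and quenched large deviations for random walks in random environments in dimensions four and higher. \textit{Probab. Theory Related Fields} 149 (2011).

\bibitem{YZ} A. Yilmaz and O. Zeitouni. Differing averaged and quenched large deviations for random walks in random environments in dimensions two and three. \textit{Comm. Math. Phys.} 300 (2010). arXiv:0910.1169.

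\bibitem{Zygouras} N. Zygouras. Strong disorder in semidirected random polymers. arXiv:1009.2693.

\end{thebibliography}
\end{document}
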